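# Rigidity of magnetic billiards at every field strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a billiard in a nonzero constant magnetic field on the plane, the sphere or the hyperbolic plane. We prove that a $C^2$ boundary arc has constant geodesic curvature as soon as there is, near that arc, a first integral that is polynomial or rational in the velocity. The same holds for analytic integrals that are algebraic in the velocity. No assumption is made on the field strength, on convexity, or on closedness of the arc. Consequently the only bounded piecewise smooth tables with a rational integral are disks and concentric annuli. We deduce this from a stronger obstruction: an algebraic arc of nonconstant curvature cannot have even local real-analytic first integrals near both glancing directions.

## 1. Introduction

Let $M$ be the complete simply connected surface of constant curvature $K\in\{0,1,-1\}$, and fix a real number $\beta\neq0$. A particle moves with unit speed along curves of geodesic curvature $\beta$ and is reflected specularly at a curve $\gamma$. We write $s$ for arclength on $\gamma$, $\kappa$ for its geodesic curvature, and $\kappa'=d\kappa/ds$.

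Disks have a first integral linear in the velocity. Bialy and Mironov [BM1, BM2] conjectured that no other convex table has a polynomial integral, and that the same is true for broader notions of integrability.

### Previous results

- Bialy and Mironov [BM1] treated convex planar tables in a weak field, $0<\beta<\min\kappa$. A noncircular table has no polynomial integral, except possibly for finitely many $\beta$. For ellipses there are no exceptions.
- In [BM2] they proved the result with finitely many exceptions on the sphere and, for $\beta>1$, on the hyperbolic plane. They left other field strengths open, in particular the hyperbolic range $0<\beta\le1$.
- Bialy, Mironov and Shalom [BMS] proved it, again with finitely many exceptions, for planar tables in a strong field.
- Bhandari [Bh] removed the exceptional values for $C^\infty$ closed planar curves, when $1/|\beta|$ is less than half the tubular radius.

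Under a different hypothesis, total integrability in a weak field, circularity was proved by Bialy [Bi]. For $\beta=0$ the polynomial conjecture was settled by Glutsyuk [G1], following Bolotin and Bialy–Mironov, and the near-boundary Birkhoff conjecture is the subject of the preprint [O]. We use none of these results.

### New results

Let $\gamma$ be a connected embedded $C^2$ curve, either closed or an open arc. Let $U\subset M$ be a connected open set which, near each point of $\gamma$, coincides with one side of $\gamma$.

A **rational integral** is a quotient $\Phi=P/Q$ with the following properties.

- $P$ and $Q$ are continuous real functions of the unit vectors $(x,v)$ with $x\in U\cup\gamma$. They are polynomials of bounded degree in $v$, and $Q(x,\cdot)\not\equiv0$ for all but finitely many $x$.
- $\Phi$ is nonconstant, but it is constant along every trajectory arc in $U$ on which $Q\ne0$.
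- $\Phi$ takes equal values, when defined, at vectors exchanged by reflection at $\gamma$.

Polynomial integrals are the case $Q=1$.

**Theorem A.** *Let $\beta\ne0$, and suppose that one of the following holds.*

*(a) There is a rational integral.*

*(b) On a connected neighbourhood of each of the two curves $\{(\gamma(s),\pm\dot\gamma(s))\}\subset T^1M$ there is a nonconstant real-analytic function that is invariant under the flow and the reflection, and is algebraic in $v$ for each fixed $x$.*

*Then $\gamma$ has constant geodesic curvature.*

The theorem of [Bh] is the special case in which $K=0$, $Q=1$, the data are $C^\infty$, the curve is closed and the field is strong. Ellipses show that the assumption $\beta\neq0$ is necessary.

**Corollary B.** *Let $\beta\neq0$. Let $\Omega\subset M$ be a bounded connected domain whose boundary is a nonempty finite disjoint union of piecewise $C^2$ simple closed curves. There is a function that is a rational integral on $\Omega$ for every smooth open boundary arc if and only if $\Omega$ is a geodesic disk or an annulus between concentric circles.*

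This proves the polynomial Bialy–Mironov conjecture in all three geometries and for all field strengths.

The next theorem drops every algebraic assumption on the integral. A trajectory that crosses $\gamma$ at a small angle, at a point where $\kappa\ne\beta$, has a second crossing nearby. Passing to that crossing and reflecting defines the **glancing map** $T_+$ (see §2.2). Reversing the orientation of $\gamma$ gives $T_-$. In the weak and strong regimes above, $T_\pm$ are the billiard map near the two boundary circles of its phase cylinder.

A **local analytic integral** of $T_\pm$ is a nonconstant invariant real-analytic germ at some point of zero angle. Allowing meromorphic germs changes nothing, since such a germ or its reciprocal is analytic at a generic point of zero angle.

**Theorem C.** *Let $\gamma$ be a connected real-analytic curve of nonconstant curvature. Suppose that either*

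*(i) $\gamma$ lies on an algebraic curve, or*

*(ii) $\gamma$ is closed and $\Pi(\kappa,\kappa')=0$ for some nonzero polynomial $\Pi$.*

*Then for every $\beta\ne0$ at least one of $T_+,T_-$ has no local analytic integral.*

**Corollary D.** *For a noncircular planar ellipse and any $\beta\neq0$, neither $T_+$ nor $T_-$ has a local analytic integral.*

This agrees with the numerical observations of Robnik and Berry [RB]. We do not settle the case of analytic integrals with an arbitrary non-algebraic boundary.

### Method

An analytic integral forces the formal logarithm of the glancing map to converge. This logarithm corresponds to the interpolating Hamiltonian of Marvizi and Melrose [MM]. We spread its convergence over the complexified curve by a Bernstein–Walsh argument, an idea used for normal forms by Pérez-Marco [PM]. We then rescale at special complex points, in the spirit of Glutsyuk's quasihomogeneous limits [G2], and prove that the logarithms of the limit models diverge. What remains is a Riccati equation for $\kappa$, which the curves in Theorem C cannot satisfy.

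## 2. The glancing map and its logarithm

### 2.1. Frames

Realize $M$ as the component of $\{x_0^2+K(x_1^2+x_2^2)=1\}\subset\mathbb R^3$ through $(1,0,0)$, with metric $K\,dx_0^2+dx_1^2+dx_2^2$. The word "algebraic" refers to these coordinates. Let $J$ be rotation by $\pi/2$.

The matrices $g$ with columns $(x,v,Jv)$ identify $T^1M$ with the group of orientation-preserving isometries. Its Lie algebra has the basis

$$
E=\begin{pmatrix}0&-K&0\\1&0&0\\0&0&0\end{pmatrix},\qquad
R=\begin{pmatrix}0&0&0\\0&0&-1\\0&1&0\end{pmatrix},\qquad N=[R,E],
$$

and $[R,N]=-E$. We regard these as left-invariant vector fields. The field $R$ rotates $v$, and $X=E+\beta R$ generates the magnetic flow. The frame $g(s)$ of $\gamma$ satisfies

$$
g'=g(E+\kappa R)=g(X+kR),\qquad k:=\kappa-\beta. \tag{1}
$$

The map $\mu=\beta x+Jv$ satisfies $X\mu=0$, $R\mu=-v$ and $N\mu=\beta Jv-Kx$, so it has rank two. Locally, two of its components are therefore coordinates on the space of trajectories. We call them $(\mu_1,\mu_2)$.

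### 2.2. The glancing map

Let $\gamma$ be analytic and let $n$ be the signed distance to $\gamma$. Define $S(n)$ by $S_{nn}=-KS$, $S(0)=0$, $S_n(0)=1$, and put $C=S_n$. The metric is $D^2ds^2+dn^2$ with $D=C-\kappa S$.

Let $\theta$ be the angle from $\partial_s$ to the velocity. With $s$ as independent variable, trajectories satisfy $n'=D\tan\theta$ and $\theta'=\beta D\sec\theta+D_n$. That is,

$$
\begin{aligned}
n'&=(C-\beta S-kS)\tan\theta,\\
\theta'&=-k\,(C+\beta S\sec\theta)+\beta C(\sec\theta-1)-(K+\beta^2\sec\theta)S.
\end{aligned}\tag{2}
$$

This system makes sense for any holomorphic function $k(s)$. It has the form

$$
n'=\theta\,\bigl(1+O(|n|+|\theta|)\bigr),\qquad \theta'=-k(s)+O(|n|+|\theta|). \tag{3}
$$

Consider any holomorphic system (3) with $k\ne0$. The solution that starts at time $s$ from $(0,\theta)$ satisfies

$$
n(s+h)=h\Bigl(\theta-\tfrac12k(s)h+O\bigl((|h|+|\theta|)^2\bigr)\Bigr).
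$$

By the implicit function theorem, the second factor vanishes at a unique small $h=h(s,\theta)$. The **glancing map** sends $(s,\theta)$ to the pair consisting of $s+h$ and minus the angle at time $s+h$. Thus

$$
T(s,\theta)=\bigl(s+2\theta/k(s)+O(\theta^2),\ \theta+O(\theta^2)\bigr). \tag{4}
$$

It is holomorphic, and depends holomorphically on any holomorphic parameters of the system.

For (2) this is the map $T_+$. The map $T_-$ is obtained by replacing $(s,\kappa)$ with $(-s,-\kappa)$.

### 2.3. The logarithm

By (4), the operator $T^*-1$ raises the order of vanishing in $\theta$. Hence $\log T^*=\sum_{j\ge1}(-1)^{j-1}(T^*-1)^j/j$ is a well-defined formal vector field

$$
V=\sum_{j\ge1}\theta^j\bigl(a_j(s)\,\partial_s+b_j(s)\,\theta\partial_\theta\bigr). \tag{5}
$$

Each $a_j$ and $b_j$ is a polynomial in finitely many Taylor coefficients of $T$ in $\theta$ and their $s$-derivatives. So all of them are holomorphic, also in parameters, wherever $T$ is defined along $\theta=0$. The construction commutes with coordinate changes that preserve $\{\theta=0\}$. If $V$ converges, then $T$ is its time-one map.

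**Lemma 1.** *If the glancing map of (2) has a local analytic integral, then $V$ converges near $(s_*,0)$ for some real $s_*$.*

*Proof.* System (2) is Hamiltonian in the variables $(n,\sin\theta)$, with $\mathcal H=-D\cos\theta-\beta\int_0^nD\,dn$. Its solutions are the characteristics of the closed form $d\sin\theta\wedge dn-d\mathcal H\wedge ds$. On $\{n=0\}$ this form equals $\sin\theta\,ds\wedge d\theta$, which is also invariant under $\theta\mapsto-\theta$. So $T$ preserves $\sin\theta\,ds\wedge d\theta$.

Let $\Psi$ be the integral. The terms of order $\theta$ in $\Psi\circ T=\Psi$ show that $\Psi(s,0)$ is constant. Subtract this constant. Near a generic real point $(s_*,0)$ we can then write $\Psi=I^m$, where $m\geq1$ and $I/\theta$ is holomorphic and nonvanishing. The ratio $(I\circ T)/I$ is an $m$-th root of unity and equals $1$ on $\theta=0$. Hence $I\circ T=I$.

Write the invariant form as $I\rho(s,I)\,ds\wedge dI$ with $\rho\neq0$, and put $t=\int_{s_*}^s\rho\,ds$. In the coordinates $(t,I)$, the map $T$ preserves $I$ and $dt\wedge dI$. Therefore $T(t,I)=(t+\nu(I),I)$ with $\nu(0)=0$, and $V=\nu(I)\partial_t$ converges. ∎

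## 3. Two divergence lemmas

Our scaling limits are systems of the form (3), with variables $(u,z,y)$ in place of $(s,n,\theta)$:

$$
\frac{dz}{du}=y,\qquad \frac{dy}{du}=-q(u). \tag{6}
$$

**Lemma 2.** *Let $\alpha>0$ and $q(u)=(1+u)^{\alpha-1}$. If the logarithm $V_0$ of the glancing map $T_0$ of (6) converges near the origin, then $\alpha=1$.*

*Proof.* **Step 1: reduction to one variable.** Put $x=1+u$ and $w=x^\alpha/y$. The quantities

$$
x^\alpha+\alpha y,\qquad x^{\alpha+1}+(\alpha+1)(xy-z)
$$

are constant along solutions of (6). At $z=0$ they equal $x^\alpha(1+\alpha/w)$ and $x^{\alpha+1}(1+(\alpha+1)/w)$. Eliminate $x$, and recall that reflection changes the sign of $w$. We find that $w_1=w\circ T_0$ satisfies

$$
G(w_1)=G(-w),\qquad
G(w):=(\alpha+1)\log\Bigl(1-\frac{\alpha}{w}\Bigr)-\alpha\log\Bigl(1-\frac{\alpha+1}{w}\Bigr). \tag{7}
$$

With principal logarithms, $G$ is holomorphic off $[0,\alpha+1]$. At infinity,

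$$
G(w)=\tfrac12\alpha(\alpha+1)\bigl(w^{-2}+\tau w^{-3}+\cdots\bigr),\qquad \tau=\tfrac23(2\alpha+1)>0 .
$$

Since $w_1/w\to1$ as $y\to0$, equation (7) gives $w_1=f(w)$ for a unique real germ $f(w)=w+\tau+O(1/w)$. The symmetry of (7) gives $f(-f(w))=-w$.

Use $1/w$ as a coordinate at infinity. Because $w\circ T_0=f(w)$, the formal logarithm of $f$ applied to $1/w$ equals $V_0(1/w)$, so it converges. Thus $f$ is the time-one map of a real field $W(w)\partial_w$, with $W$ holomorphic at $\infty$ and $W(\infty)=\tau$.

The map $w\mapsto-w$ conjugates $f$ to $f^{-1}$, so $W$ is even. Hence $dw/W$ has no residue at $\infty$. Inverting its odd primitive gives a real function $\varphi(t)=\tau t+O(1/t)$, univalent in a full neighbourhood of $\infty$, such that

$$
G(\varphi(t+1))=G(-\varphi(t)). \tag{8}
$$

For large $|t|$, the numbers $\operatorname{Im}\varphi(t)$ and $\operatorname{Im}t$ have the same sign.

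**Step 2: geometry of $G$ and $f$.** We have

$$
G'(w)=-\frac{\alpha(\alpha+1)}{w(w-\alpha)(w-\alpha-1)}. \tag{9}
$$

The boundary values of $G$ from the upper half-plane $\mathbb H$ map the four real intervals bijectively as follows.

| Interval | Image |
|---|---|
| $(-\infty,0)$ | $(0,\infty)$, increasing |
| $(0,\alpha)$ | $\mathbb R+i\pi$ |
| $(\alpha,\alpha+1)$ | $\mathbb R-i\alpha\pi$ |
| $(\alpha+1,\infty)$ | $(0,\infty)$, decreasing |

So $G$ is the Schwarz–Christoffel conformal map of $\mathbb H$ onto the slit strip

$$
\Sigma=\{-\alpha\pi<\operatorname{Im}<\pi\}\setminus[0,\infty).
$$

It maps the lower half-plane conformally onto the mirror image

$$
\Sigma^*=\{-\pi<\operatorname{Im}<\alpha\pi\}\setminus[0,\infty).
$$

Equation (7) extends $f$ to a real-analytic diffeomorphism $(0,\infty)\to(\alpha+1,\infty)$ with $f'>0$. By (9), $G(-w)<G(w)$ for $w>\alpha+1$. Hence $f(w)>w$ for all $w>0$, and the iterates $f^j(w)$ tend to $+\infty$.

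Since $f'>0$, the map $f$ sends points of $\mathbb H$ near a positive real point into $\mathbb H$, and $G(f(w))=G(-w)$ holds at such points.

**Step 3: $\varphi$ extends to a holomorphic map $\mathbb H\to\mathbb H$.** Let $h_0$ be the infimum of those $h\geq0$ for which $\varphi$ continues to a holomorphic map $\{\operatorname{Im}t>h\}\to\mathbb H$. It is finite, and (8) holds on $\{\operatorname{Im}t>h_0\}$.

Suppose $h_0>0$. Call a point of the line $\operatorname{Im}t=h_0$ *good* if $\varphi$ extends to a disc around it with values in $\mathbb H$. All points of the line with $|t|$ large are good. So if there is a bad point, there is a bad point $t_1$ such that $t_1-1$ is good.

By (8), the function $G(\varphi(t))=G(-\varphi(t-1))$ then extends holomorphically to $t_1$. Its value there lies in $\Sigma^*$ and in the closure of $\Sigma$. This value is not in $\Sigma$, since otherwise applying $G^{-1}$ would make $t_1$ good. It is not on the slit, since it lies in $\Sigma^*$. So it lies on one of the two boundary lines of $\Sigma$. Consequently $\varphi(t)$ tends to a positive real number $w_*$ as $t\to t_1$ from above.

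For such $t$, both $\varphi(t+1)$ and $f(\varphi(t))$ lie in $\mathbb H$ and have the same image under $G$, so they are equal. By induction, $\varphi(t+j)\to f^j(w_*)\in\mathbb R$ for every $j\ge0$. This is impossible, because $t_1+j$ is good for large $j$.

Thus every point of the line is good. By compactness and the behaviour of $\varphi$ near $\infty$, we can lower $h_0$, which is a contradiction. Hence $h_0=0$.

**Step 4: conclusion.** Fix $w_*>0$ and take $j$ large. For $w\in\mathbb H$ close to $w_*$, the points $w,f(w),\dots,f^j(w)$ lie in $\mathbb H$, and $f^j(w)=\varphi(t)$ for some $t\in\mathbb H$. Then

$$
G(-f^{j-1}(w))=G(\varphi(t))=G(-\varphi(t-1)).
$$

Since $G$ is injective on the lower half-plane, $f^{j-1}(w)=\varphi(t-1)$. Repeating this gives $w=\varphi(t-j)$. Now (8) yields $G(w)\in\Sigma^*$, so

$$
-\pi<\operatorname{Im}G(w)<\alpha\pi .
$$

Let $w\to w_*$. The choice $w_*\in(0,\alpha)$ gives $\alpha\ge1$, and the choice $w_*\in(\alpha,\alpha+1)$ gives $\alpha\le1$. ∎

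**Lemma 3.** *Let $m\geq1$. Consider systems of the form (3) in $(u,z,y)$ that depend holomorphically on a parameter $\xi$ and agree, modulo $\xi^{m+1}$, with (6) for $q=1+\xi^mr(u)$. Suppose that the logarithm $V_\xi$ is holomorphic in $(\xi,u,y)$ near the origin. Then there is a constant $c_1$ with $|r^{(2j-1)}(0)|\le c_1^{\,j}$ for all $j\ge1$.*

*Proof.* Suppose a solution of (6) has $z=0$ at $u$ and at $u+h$. Its initial angle $y$ and reflected final angle $y_1$ are

$$
y=h\int_0^1(1-t)\,q(u+ht)\,dt,\qquad y_1=h\int_0^1t\,q(u+ht)\,dt .
$$

Thus, modulo $\xi^m$, we have $T_\xi(u,y)=(u+2y,y)$ and $V_\xi=2y\,\partial_u$. Write $V_\xi y=\xi^mW(u,y)+O(\xi^{m+1})$, with $W$ holomorphic.

From now on put $h=2y$. Compare the coefficients of $\xi^m$ in the identity

$$
y\circ T_\xi-y=\int_0^1(V_\xi y)\circ\exp(tV_\xi)\,dt .
$$

This gives

$$
h\int_0^1(2t-1)\,r(u+ht)\,dt=\int_0^1W(u+ht,y)\,dt .
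$$

Let $\Delta=h\partial_u$. As an identity of formal series in $h$, the last equation reads

$$
h\Bigl(\frac{e^\Delta+1}{\Delta}-\frac{2(e^\Delta-1)}{\Delta^2}\Bigr)r=\frac{e^\Delta-1}{\Delta}\,W .
$$

The operator on the right is formally invertible. Therefore

$$
W=h\Bigl(\coth\frac\Delta2-\frac2\Delta\Bigr)r=\sum_{j\ge1}\frac{2\,\mathrm B_{2j}}{(2j)!}\,h^{2j}\,r^{(2j-1)}(u),
$$

where $\mathrm B_{2j}$ are the Bernoulli numbers. This is the Taylor series of $W$ in $h$, so it converges. Since $|\mathrm B_{2j}|/(2j)!\ge2(2\pi)^{-2j}$, the bound follows. ∎

## 4. The obstruction on the complexified curve

Let $Y$ be a compact connected Riemann surface, $\omega\not\equiv0$ a meromorphic 1-form on $Y$, and $k$ a nonconstant meromorphic function. Let $\mathcal P$ be the finite set of zeros and poles of $\omega$ and of $k$.

On $Y\setminus\mathcal P$, use local primitives $s$ of $\omega$ as coordinates and form the system (2). These coordinates differ by translations. Hence the coefficients $a_j,b_j$ in (5) are single-valued holomorphic functions on $Y\setminus\mathcal P$.

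**Proposition 4.** *Suppose that $V$ converges near $(p_*,0)$ for one point $p_*\in Y\setminus\mathcal P$. Then the function $dk/(k\omega)$ is holomorphic at every point of $Y$ where $\omega$ and $k\omega$ are both holomorphic.*

*Proof.* The assertion is trivial outside $\mathcal P$.

**Step 1: rescaling.** Let $p\in\mathcal P$ be arbitrary, with local coordinate $\xi$ vanishing at $p$. Put

$$
a=1+\operatorname{ord}_p\omega,\qquad b=1+\operatorname{ord}_p(k\omega),
$$

so that $\operatorname{ord}_pk=b-a$. Write $\omega=\xi^{a-1}e(\xi)\,d\xi$ with $e(0)\neq0$. Choose an integer $L\geq a$ such that both

$$
\ell=\xi^L\qquad\text{and}\qquad\delta=\xi^Lk(\xi)
$$

vanish at $\xi=0$.

The point at arclength $\ell u$ from the point $\xi\ne0$ has coordinate $\xi\zeta(\xi,u)$, where

$$
\partial_u\zeta=\xi^{L-a}\zeta^{1-a}/e(\xi\zeta),\qquad \zeta(\xi,0)=1 .
$$

So $\zeta$ and $q_\xi(u):=k(\xi\zeta)/k(\xi)$ are holomorphic and nonzero near $(\xi,u)=(0,0)$.

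In (2), substitute $ds=\ell\,du$, $\theta=\delta y$, $n=\ell\delta z$ and $k=(\delta/\ell)q_\xi$. We get

$$
\begin{aligned}
\frac{dz}{du}&=\Bigl(C-\beta S-\frac{\delta}{\ell}\,q_\xi S\Bigr)\frac{\tan\delta y}{\delta},\\
\frac{dy}{du}&=-q_\xi\,(C+\beta S\sec\delta y)+\beta C\ell\,\frac{\sec\delta y-1}{\delta}-(K+\beta^2\sec\delta y)\frac{\ell}{\delta}\,S ,
\end{aligned}\tag{10}
$$

with $C$ and $S$ evaluated at $\ell\delta z$. Since $S(\ell\delta z)$ is divisible by $\ell\delta$, the right-hand sides are holomorphic in $(\ell,\delta,q_\xi,z,y)$. At $\ell=\delta=0$ they reduce to $y$ and $-q_\xi$.

Thus (10) is a family of the form (3), holomorphic in $\xi$ also at $\xi=0$. Its logarithm is

$$
V_\xi=\sum_{j\geq1}y^j(A_j\partial_u+B_jy\partial_y),
$$

where all the $A_j,B_j$ are holomorphic on one closed bidisc $|\xi|,|u|\le\varepsilon$. For $\xi\ne0$, naturality of the logarithm gives

$$
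A_j=\ell^{-1}\delta^j\,a_j(\xi\zeta),\qquad B_j=\delta^j\,b_j(\xi\zeta). \tag{11}
$$

Set $u=0$. It follows that $a_j$ and $b_j$ are meromorphic at $p$, with poles of order at most $j\operatorname{ord}_p\delta$.

**Step 2: convergence spreads.** By Riemann–Roch there is a nonzero meromorphic function $\psi$ whose only pole is $p_*$ and which vanishes at each $p\in\mathcal P$ to order at least $\operatorname{ord}_p\delta$. The functions $\psi^ja_j$ and $\psi^jb_j$ are holomorphic on $Y\setminus\{p_*\}$.

Since $V$ converges at $p_*$, these functions are bounded by $c_2^{\,j}$ on a small circle around $p_*$, for some constant $c_2$. By the maximum principle, the same bound holds on all of $Y$ outside that small disc.

Fix $p\in\mathcal P$. Shrink $\varepsilon$ so that $|\zeta-1|\le\frac12$ on the bidisc, and so that $\{0<|\xi|\le2\varepsilon\}$ avoids the disc around $p_*$ and the zeros of $\psi$. By (11), there is a constant $c_3$ with

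$$
|A_j|,\ |B_j|\le c_3^{\,j}\qquad\text{for } |\xi|=\varepsilon,\ |u|\le\varepsilon .
$$

The maximum principle in $\xi$ extends this bound to the whole bidisc. So $V_\xi$ is holomorphic in $(\xi,u,y)$ near the origin.

**Step 3: the limit.** Now suppose that $\omega$ and $k\omega$ are holomorphic at $p$, that is, $a,b\ge1$. Choose $\xi$ with $\omega=d(\xi^a)$, and take $L=a$. Then $\zeta=(1+u)^{1/a}$. At $\xi=0$, system (10) is (6) with $q=(1+u)^{b/a-1}$. By Step 2 and Lemma 2, $a=b$.

Hence $k=k_0(1+c\,\xi^m+\cdots)$ with $k_0,c\ne0$ and $m\ge1$. The function $dk/(k\omega)$ has order $m-a$ at $p$, so it remains to exclude $m<a$.

If $m<a$, then $\ell,\delta=O(\xi^{m+1})$. So Lemma 3 applies to (10) with

$$
r(u)=c\bigl((1+u)^{\sigma}-1\bigr),\qquad \sigma=m/a\in(0,1).
$$

But $|r^{(j)}(0)|\ge|c|\,\sigma(1-\sigma)\,(j-2)!$ for $j\geq2$, which contradicts Lemma 3. ∎

## 5. Analytic integrals

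### Proof of Theorem C

Suppose that both $T_+$ and $T_-$ have local analytic integrals.

Consider the field generated over $\mathbb C$ by $\kappa(s)$ and $\kappa'(s)$, together with the entries of $g(s)$ in case (i). It has transcendence degree one. In case (i) this is because the unit tangent, $\kappa$ and $\kappa'$ are algebraic functions of the point of $\gamma$.

Let $Y$ be the compact Riemann surface with this function field, and put $\omega=d\kappa/\kappa'$. Near all real $s$ outside a discrete set, the generators identify the complex $s$-line locally with $Y$, and $\omega=ds$ under this identification.

By Lemma 1, Proposition 4 applies to both pairs $(\omega,\kappa-\beta)$ and $(-\omega,-\kappa-\beta)$. We claim that

$$
\chi=\frac{\kappa'}{\kappa^2-\beta^2}=\frac1{2\beta}\Bigl(\frac{\kappa'}{\kappa-\beta}-\frac{\kappa'}{\kappa+\beta}\Bigr)
$$

has no pole on $Y$. Where $\omega$ and $\kappa\omega$ are both holomorphic, this is Proposition 4. At any other point there are two cases.

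- If $\kappa$ is finite, then $\omega$ has a pole. The form $\chi\omega=d\kappa/(\kappa^2-\beta^2)$ has at most a simple pole, because $\beta\ne0$. So $\chi$ is finite.
- If $\kappa$ has a pole, then so does $\kappa\omega$. The form $\chi\kappa\omega=\kappa\,d\kappa/(\kappa^2-\beta^2)$ has a simple pole. So again $\chi$ is finite.

Hence $\chi$ is a constant $c$:

$$
\kappa'=c\,(\kappa^2-\beta^2). \tag{12}
$$

Since $\kappa$ is real and nonconstant on $\gamma$, the constant $c$ is real and nonzero. A nonconstant real solution of (12) is strictly monotone, so it is not periodic. This settles case (ii).

In case (i), $g$ is a meromorphic matrix function on $Y$ with $\det g=1$ and $g^{-1}dg=(E+\kappa R)\omega$. Take a pole of $\kappa$, of order $m\geq1$, with local coordinate $\xi$. By (12), $\omega$ is holomorphic there, and $\kappa\omega$ has a simple pole with residue $-m/c$. Continuous dependence for linear differential equations gives

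$$
g(\varepsilon)^{-1}g(\varepsilon e^{it})\longrightarrow\exp(-itmR/c)\qquad(\varepsilon\to0,\ 0\le t\le2\pi).
$$

At $t=2\pi$ the left side is the identity. The right side has eigenvalues $1$ and $e^{\pm2\pi m/c}\neq1$. This is a contradiction. ∎

### Proof of Corollary D

Let $A\neq B$ be the semiaxes and let $\vartheta$ be the normal angle. Then

$$
\kappa=\frac{H^3}{A^2B^2},\qquad H^2=A^2\cos^2\vartheta+B^2\sin^2\vartheta,\qquad \omega=\frac{d\vartheta}{\kappa}.
$$

Take $Y$ with function field $\mathbb C(e^{i\vartheta},H)$. The function $H^2$ takes every complex value at some finite $\vartheta$. Its zeros are simple, so both signs of $H$ occur on $Y$.

Hence $\kappa$ takes each of the values $\pm\beta$ at a point where $\vartheta$ is finite. At that point $\omega$ and $\kappa\omega$ are holomorphic, while $d\kappa/((\kappa\mp\beta)\omega)$ has a pole. By Lemma 1 and Proposition 4, $T_\pm$ has no local analytic integral. ∎

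## 6. Integrals algebraic in the velocity

We call a function *Nash* if it is real-analytic and algebraic. We call it *meromorphic* if it is locally a quotient of real-analytic functions. In case (a), we discard the finitely many points $x$ with $Q(x,\cdot)\equiv0$. This leaves $U$ connected.

**Lemma 5.** *Let $\Phi$ be a rational integral and let $x_*\in U\cup\gamma$. There are a neighbourhood $U_*$ of $x_*$ in $M$ and a meromorphic algebraic function on $T^1U_*$ that agrees with $\Phi$, as a rational function of $v$, over every point of $U_*\cap(U\cup\gamma)$ other than $x_*$.*

*Proof.* Let $t$ be the tangent of half the angle between $v$ and a local Nash unit vector field. For some fixed $d$, each $\Phi(x,\cdot)$ is a quotient $P_x(t)/Q_x(t)$ of polynomials of degree at most $d$.

Choose $2d+1$ distinct directions at $x_*$ with $t$ finite and $Q\ne0$. If $x_*\in\gamma$, take them pointing strictly into $U$. Follow the $i$-th trajectory for a short time, to a point $x^{(i)}\in U$.

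For $x$ near $x_*$ there is a nearby trajectory arc from $x$ to $x^{(i)}$. Its initial direction $t_i(x)$ and its final direction $v_i(x)$ are analytic in $x$. They are algebraic, because they form an isolated solution of the equation stating that $\mu$ has the same value at both ends. So $c_i(x)=\Phi(x^{(i)},v_i(x))$ is Nash.

If $x\in U\cup\gamma$ is close to $x_*$, this arc lies in $U$ after its initial point, and $Q\neq0$ along it. Hence $\Phi(x,t_i(x))=c_i(x)$.

Now consider the equations

$$
p(t_i(x))=c_i(x)\,q(t_i(x)),\qquad i=1,\dots,2d+1,
$$

for polynomials $p,q$ of degree at most $d$. They are linear in the $2d+2$ coefficients, so they have a nonzero solution $(p_x,q_x)$ with Nash coefficients. Divide the coefficients by their greatest common divisor in the ring of analytic germs at $x_*$. The ratio $p_x/q_x$ is unchanged, so it is still algebraic. Since $\dim M=2$, the coefficients now have no common zero near $x_*$, except possibly $x_*$.

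Let $x\in U\cup\gamma$ be close to $x_*$, with $x\ne x_*$. The polynomial $p_xQ_x-q_xP_x$ has degree at most $2d$ and has $2d+1$ zeros, so it vanishes. It follows that $q_x\not\equiv0$ and $\Phi(x,\cdot)=p_x/q_x$. ∎

In particular, $\Phi$ is meromorphic on the connected manifold $T^1U$, so it is nonconstant on every open subset. Its extensions across $\gamma$ satisfy $X\Phi=0$ by the identity theorem.

### Proof of Theorem A

Fix $s_0$ such that $\kappa(s_0)\ne\pm\beta$ and $\gamma(s_0)$ was not discarded. We show that $\kappa$ is constant near $s_0$. This suffices: the continuous function $\kappa$ then takes only countably many values, so it is constant.

**Step 1: near $g(s_0)$ we have $\Phi=F(\mu_1,\mu_2)$, with $F$ nonconstant, meromorphic and algebraic.** In case (a) this follows from Lemma 5 and $X\Phi=0$.

In case (b), $F$ is analytic, and only algebraicity needs proof. Take two short geodesic segments transverse to the trajectory of $g(s_0)$, at two distinct points close to $\gamma(s_0)$. The intersections with these segments give Nash coordinates $(y_1,y_2)$ on the space of nearby trajectories. By hypothesis, $F$ is algebraic in $y_2$ for each real $y_1$.

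So for some $d$, the Wronskian in $y_2$ of the functions $y_2^iF^j$, $0\le i,j\le d$, vanishes identically for uncountably many $y_1$. It then vanishes for all nearby complex $y_1$. The same holds with the variables exchanged. Finally, a holomorphic function on a bidisc that is algebraic in each variable separately is algebraic [BoM, Chapter IX].

**Step 2: $\gamma$ is algebraic on each side of $s_0$.** Since $k(s_0)\neq0$, equation (1) shows that $\Gamma(s)=(\mu_1,\mu_2)(g(s))$ is a regular $C^1$ curve near $s_0$. Let $\mathcal I$ be a short open interval with endpoint $s_0$.

Indeterminacy points of $F$ are isolated. So $F$ is an analytic map to $\mathbb{RP}^1$ near each point of $\Gamma(\mathcal I)$. The reflection law says that $\Phi(g(s)e^{\theta R})$ is even in $\theta$, so $R\Phi=0$ at $g(s)$. Together with $X\Phi=0$ and (1), this shows that $F\circ\Gamma$ is constant on $\mathcal I$.

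A level set of a nonconstant algebraic function lies in an algebraic curve. So $f\circ\Gamma=0$ on $\mathcal I$ for some nonzero squarefree real polynomial $f$. The curve $f=0$ has finitely many singular points. After shortening $\mathcal I$, we therefore have $df\ne0$ on $\Gamma(\mathcal I)$.

Put $\phi=f(\mu_1,\mu_2)$. Then $X\phi\equiv0$ and $\phi(g(s))=0$. By (1), $R\phi=0$ at $g(s)$. Since $d\phi\ne0$, it follows that $N\phi\ne0$ there, and so

$$
X(R\phi)=-N\phi\ne0 .
$$

The polynomials $\phi$ and $R\phi$ thus have independent differentials at $g(s)$. Hence $g(\mathcal I)$ is a smooth arc of the algebraic set $\{\phi=R\phi=0\}$, which is one-dimensional along it. Therefore $\gamma|_{\mathcal I}$ is analytic and algebraic.

**Step 3: application of Theorem C.** Put $\Psi(s,\theta)=\Phi(g(s)e^{\theta R})$. Near $(s,0)$ with $s\in\mathcal I$, either $\Psi$ or $1/\Psi$ is analytic.

The function $\Psi$ is invariant under $T_+$, because the two crossings of a trajectory have the same $\mu$ and $\Psi$ is even in $\theta$. It is nonconstant, because the trajectories that cross $\gamma$ transversally fill an open set. So $T_+$ has a local analytic integral. The same argument with the opposite orientation applies to $T_-$.

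By Theorem C(i), $\kappa$ is constant on $\mathcal I$. This holds on both sides of $s_0$, so by continuity $\kappa$ is constant near $s_0$. ∎

### Proof of Corollary B

Centre a disk or concentric annulus at $(1,0,0)$. For $K\neq0$, the $x_0$-component of $\mu$ is a polynomial integral. For $K=0$, so is the squared distance from the centre to $x+Jv/\beta$.

Conversely, let $\Phi$ be a rational integral. By Theorem A, each smooth boundary arc has constant curvature. By (1), its frame is $g(s)=e^{sZ}g(0)$ for some element $Z\neq0$ of the Lie algebra. So the arc lies on an orbit of the Killing field $Z$.

Orient the arc so that $k\ne0$, which is possible since $\beta\neq0$. The Hamiltonian $\mathcal H$ of Lemma 1 does not depend on $s$, so it is conserved. Hence

$$
T(s,\theta)=(s+h(\theta),\theta),\qquad h(\theta)=2\theta/k+O(\theta^2).
$$

As in Step 3 above, $\Phi$ or $1/\Phi$ gives an invariant analytic germ $\Psi=\sum_j\psi_j(s)\theta^j$. If $\psi_j$ were its first nonconstant coefficient, we would have

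$$
\Psi\circ T-\Psi=(2/k)\,\psi_j'\,\theta^{j+1}+\cdots\neq0 .
$$

So $\Psi$ does not depend on $s$, and neither does $\Phi(e^{sZ}g(0)e^{\theta R}e^{tX})$. Thus the vector field $g\mapsto Zg$ annihilates $\Phi$ on an open subset of $T^1\Omega$. By the identity theorem, it does so everywhere.

Suppose two boundary arcs give linearly independent elements $Z_1,Z_2$. On the open set where $d\Phi\ne0$, the three vectors $Z_1g$, $Z_2g$, $gX$ lie in $\ker d\Phi$. Hence $gXg^{-1}\in\operatorname{span}(Z_1,Z_2)$ on that set, and by analyticity for all $g$.

But the conjugates of $X$ span an ideal. This ideal contains $[R,X]=N$, then $[R,N]=-E$, and then $R=(X-E)/\beta$. It is therefore three-dimensional, a contradiction.

So all boundary arcs lie on orbits of a single Killing field. This field has constant nonzero length along each arc, so the endpoints of an arc lie on the same orbit as its interior. Distinct orbits are disjoint, so each boundary component is one closed orbit. Closed orbits of a single Killing field are concentric geodesic circles. Since $\Omega$ is bounded and connected, it is a disk or a concentric annulus. ∎
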